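# Gaussian Surface Area of Spectrahedra: Matrix Chaos and the Tracy–Widom Exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Gaussian surface area of a spectrahedron, the solution set of a $k\times k$ linear matrix inequality. For diagonal coefficients it is $O(\sqrt{\log k})$ by Nazarov's inequality. For arbitrary signed and noncommuting coefficients, general convexity gives only $O(k^{1/2})$. We show that the largest possible value is $k^{1/6+o(1)}$, uniformly in the number of variables. The proof combines a weighted estimate for the Wiener chaos expansion of a matrix exponential with an optimal transport argument. As a consequence, no Gaussian symmetric matrix whose quadratic forms have variance at least one on the unit sphere can concentrate its largest eigenvalue below the Tracy–Widom scale, up to a factor $k^{o(1)}$. We give applications to Gaussian approximation and agnostic learning.

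## 1 Introduction

Gaussian approximation over a class of sets requires control of the probability near their boundaries. For polytopes with $k$ facets, Nazarov's bound $O(\sqrt{\log k})$ on the Gaussian surface area provides this control [15, 17]. It underlies high-dimensional central limit theorems [7], invariance principles for polytopes [12] and agnostic learning algorithms [15]. When a maximum of coordinates is replaced by a largest eigenvalue, the polytope becomes a spectrahedron
$$
S=\{x\in\mathbb R^n:\ x_1A_1+\dots+x_nA_n\preceq A_0\},\tag{1}
$$
where $A_0,\dots,A_n$ are real symmetric $k\times k$ matrices.

The difficulty is that the coefficients have no common eigenbasis. The set (1) is cut out by one half-space for every vector in $\mathbb R^k$, and discretizing these vectors replaces $\log k$ by $k$. The Gaussian orthogonal ensemble shows that some power of $k$ is unavoidable. The problem is to find that power.

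Arunachalam and Yao [2] began extending the polytope theory to spectrahedra. They assumed positive semidefinite coefficients and left the signed case open. To our knowledge, the best general bound has been $O(k^{1/2})$. It follows from Ball's bound $O(n^{1/4})$ for convex sets [3], since one may assume $n\le k^2$. Ball's bound has the right order [17] (see [13] for recent constants), so convexity alone gives nothing better. Kane's theorem on polynomial threshold functions [14], applied to the determinant, gives $O(k)$. Recent density bounds for Gaussian maxima [22] still depend on the number of linear constraints.

Our approach has a parallel in the treatment of canonical $U$-statistics by Cai and Hu [4]. They study a maximum of signed quadratic forms with unrelated eigensystems. Instead of diagonalizing the forms jointly or truncating their spectra, they retain a joint Wiener chaos on one Gaussian space and pay only logarithmically for the number of coordinates. A largest eigenvalue is also a maximum of signed quadratic forms, now with random coefficients. We retain the full matrix-valued chaos expansion of $\exp(\beta\sum_i g_iA_i)$. The matrix size enters its norm only through the squared Frobenius norm of the identity, and hence enters our estimates through $\log k$.

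The estimates needed to carry this out differ from those in [4]. Running the Ornstein–Uhlenbeck semigroup backwards on the matrix exponential produces a symmetric hyperbolic system, to which we apply the energy method of Friedrichs [9]. An exponential weight in the manner of Davies [8], built from the distance to $S$, reduces the energy estimate to the matrix inequality (1). The resulting square-root gain is analogous to the Carne–Varopoulos bound [5]. We convert it into a statement about boundary layers using the action identity for Schrödinger bridges [6, 10], displacement convexity [16], and the normal-ray argument of Nazarov [17].

The paper makes three contributions.

(i) We prove that the maximal Gaussian surface area of (1) lies between $ck^{1/6}$ and $k^{1/6}\exp\{C(\log\log k)^2\}$. No positivity, regularity or conditioning assumption is made.

(ii) We give a bound that adapts to an effective rank $r(S)\lesssim k$. The dependence $r(S)^{1/2}$ valid for general convex sets improves to $r(S)^{1/6}k^{o(1)}$.

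(iii) We deduce a matrix form of Nazarov's anti-concentration inequality with the optimal power of $k$, and a Kolmogorov approximation for largest eigenvalues of signed matrix sums.

Section 2 formulates the problem and states the bounds. Section 3 presents the two estimates behind them, and Section 4 gives the applications. Complete proofs appear in the supplementary material after Section 5.

## 2 Gaussian surface area

### 2.1 Preliminaries

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$, let $\varphi$ be its density, and let $g\sim\gamma$. The constants $c,C$ and those implicit in $\lesssim$ are universal. We write $\|\cdot\|$ and $\|\cdot\|_{\mathrm F}$ for the operator and Frobenius norms, and $\mathbb B(y,u)$ for a closed Euclidean ball.

Let $S\ne\mathbb R^n$ be closed and convex with nonempty interior. Write $d_S$ for the distance to $S$, and $b_S(\nu)=\sup_{x\in S}x\cdot\nu$ for its support function. Almost every $x\in\partial S$, with respect to surface measure $\mathcal H$, is *regular*, meaning that it has a unique outer unit normal $\nu(x)$. The Gaussian surface area is
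$$
\Gamma(S)=\int_{\partial S}\varphi\,d\mathcal H .
$$

The Ornstein–Uhlenbeck semigroup is $P_\tau f(x)=\mathbb E f(e^{-\tau}x+\sqrt{1-e^{-2\tau}}\,g)$, with generator $\mathcal L=\Delta-x\cdot\nabla$. We identify probability measures with their densities relative to $\gamma$. Put $\operatorname{Ent}(p)=\int p\log p\,d\gamma$, and let $W_2$ be the quadratic Wasserstein distance. We use three standard facts about densities with finite second moments.

* **(T1)** [19, 11] $W_2(p,\gamma)^2\le2\operatorname{Ent}(p)$. For smooth positive $p$, also $2\operatorname{Ent}(p)\le\int|\nabla\log p|^2p\,d\gamma$.
* **(T2)** [16] If $(Y,X)$ is a $W_2$-optimal coupling, the entropy of the law of $(1-\theta)Y+\theta X$ is convex in $\theta\in[0,1]$.
* **(T3)** [1, Theorem 8.3.1] If a weakly continuous curve $\rho_s$ solves the continuity equation with velocity $\xi_s$, then $W_2(\rho_s,\rho_{s'})\le\int_s^{s'}\|\xi_u\|_{L^2(\rho_u)}\,du$.

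### 2.2 Problem formulation

Write $A(x)=\sum_{i=1}^n x_iA_i$. For $k\ge3$, define
$$
\Gamma_k=\sup\Gamma(S),
$$
where the supremum runs over all $n$ and all sets (1) of size $k$ with nonempty interior and $S\neq\mathbb R^n$.

Define the effective rank of $S$ by
$$
M(y)=\sup\{y\cdot\nu(x):x\in\partial S\text{ regular}\},\qquad r(S)=1\vee\{\mathbb EM(g)\}^2 .
$$
It is invariant under translations of $S$ and is at most $n$. For a polytope with $k$ facets it is $O(\log k)$. Nazarov's argument gives $\Gamma(S)\lesssim r(S)^{1/2}$ for every convex set, and his random polytopes attain this order [17].

### 2.3 Surface area bounds

**Theorem 2.1.** *Every spectrahedron of size $k\ge3$ satisfies*
$$
\Gamma(S)\le r(S)^{1/6}\exp\{C(\log\log k)^2\}.
$$

Thus a small matrix representation reduces the general convex bound to its cube root. This is consistent with Nazarov's examples, which have exponentially many facets.

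**Proposition 2.2.** *Every spectrahedron of size $k$ satisfies $r(S)\lesssim k$.*

These two statements give the upper bound in the main theorem.

**Theorem 2.3 (Maximal surface area and sharpness).** *For all $k\ge3$,*
$$
c\,k^{1/6}\le\Gamma_k\le k^{1/6}\exp\{C(\log\log k)^2\}.
$$

The lower bound is a direct consequence of the Tracy–Widom theorem [20]. The new content is that no other linear matrix inequality has a larger exponent.

### 2.4 Anti-concentration bounds

**Corollary 2.4.** *Let $G$ be a real symmetric $k\times k$ matrix with jointly Gaussian entries and arbitrary mean. Suppose that $\operatorname{Var}(v^\top Gv)\ge\underline\sigma^2>0$ for every unit vector $v$. Then, for every $u>0$,*
$$
\sup_{z\in\mathbb R}\mathbb P\{z<\lambda_{\max}(G)\le z+u\}\le\frac{\Gamma_k\,u}{\underline\sigma}.
$$
*In particular, $\operatorname{Var}\lambda_{\max}(G)\ge\underline\sigma^2k^{-1/3-o(1)}$.*

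As in Nazarov's inequality, only a lower bound on the variances is needed. The covariance of the entries may be singular. The Gaussian orthogonal ensemble shows that the power of $k$ is optimal.

## 3 Matrix chaos and boundary layers

Write $\lambda_A(x)=\lambda_{\max}(A(x))$. For $\beta\ge0$ and $\tau>0$, define
$$
\Psi_\beta(x)=\mathbb E\exp\Big\{\beta A\big(e^\tau x+\mathrm i\sqrt{e^{2\tau}-1}\,g\big)\Big\}.
$$

**Proposition 3.1.** *The matrix $\Psi_\beta(x)$ is real, $P_\tau\Psi_\beta=e^{\beta A(\cdot)}$, and $\|\Psi_\beta(x)\|\le\exp\{\beta e^\tau\lambda_A(x)\}$. For every $z>0$, with $K=\{\lambda_A\le z\}$,*
$$
\int\|\Psi_\beta\|_{\mathrm F}^2\,\exp\Big(-\frac{d_K^2}{2\tanh\tau}\Big)\,d\gamma\le k\,e^{2\beta z\cosh\tau}.\tag{2}
$$

If $e^{\beta A(g)}=\sum_mF_m$ is the Wiener chaos expansion, then $\Psi_\beta(g)=\sum_me^{\tau m}F_m$. By (2), this amplification of the high orders costs only $\exp\{O(\beta z\tau^2)\}$ near $K$. The quadratic dependence on $\tau$ is the source of the exponent $1/6$. The weight allows all the constraints to be treated together, however unequal their variances.

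To state the geometric consequence, let $\mathcal P_N$ be the class of maps $A$ with $n,k\le N$ and $\|A(x)\|\le N|x|$ for all $x$. Put $S_A=\{\lambda_A\le1\}$ and
$$
m_N(\varepsilon,\sigma)=\sup_{A\in\mathcal P_N}\gamma\{y:\ d_{S_A}(y)\le\varepsilon,\ \lambda_A(y)\ge1+\sigma\varepsilon\}.
$$
This is the mass of an outer layer of thickness $\varepsilon$ across which $\lambda_A$ has slope at least $\sigma$.

**Proposition 3.2.** *Let $N$ exceed a universal constant $N_0$, and put $L=100\log N$ and $C_0=10^5$. Suppose that $N^{-2}\le\sigma\le\varepsilon\le1$ and*
$$
t:=(\sigma\varepsilon)^{1/4}/L\ \ge\ C_0L\varepsilon .
$$
*Then*
$$
\frac{m_N(\varepsilon,\sigma)}{\varepsilon}\lesssim L^2\Big\{1+\frac{m_N(t,\sigma/(C_0L))}{t}\Big\}.
$$

Up to logarithmic factors, mass per unit thickness therefore persists from thickness $\varepsilon$ to thickness $(\sigma\varepsilon)^{1/4}$. Iteration reaches the fixed point $\varepsilon\approx\sigma^{1/3}$ in $O(\log\log N)$ steps. At that point it suffices to bound the mass by one. Theorem 2.1 follows by starting from $\sigma\asymp r(S)^{-1/2}$.

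## 4 Applications

### 4.1 Gaussian approximation of the largest eigenvalue

We combine Corollary 2.4 with blockwise Lindeberg replacement, following the two-part scheme of [4].

**Corollary 4.1.** *Let $Y_1,\dots,Y_m$ be independent centered symmetric $k\times k$ random matrices. Let $G_1,\dots,G_m$ be independent centered Gaussian matrices with the same respective covariances, and put $M_3=\sum_i\mathbb E(\|Y_i\|^3+\|G_i\|^3)$. Suppose that $\sum_i\operatorname{Var}(v^\top Y_iv)\ge\underline\sigma^2>0$ for all unit $v$. Then, for every symmetric $A_0$,*
$$
\sup_z\Big|\mathbb P\Big\{\lambda_{\max}\Big(A_0+\sum_iY_i\Big)\le z\Big\}-\mathbb P\Big\{\lambda_{\max}\Big(A_0+\sum_iG_i\Big)\le z\Big\}\Big|
\lesssim\Big(\frac{M_3\,\Gamma_k^3\log^2k}{\underline\sigma^3}\Big)^{1/4}.
$$

The explicit dimension factor is $k^{1/8+o(1)}$, whereas Ball's bound gives $k^{3/8+o(1)}$ in the same argument. For $Y_i=\pm A_i$ with independent uniform signs, $M_3\lesssim\sum_i\|A_i\|^3$, and the $A_i$ may be indefinite.

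### 4.2 Agnostic learning

By [15], a class of sets with Gaussian surface area at most $\Gamma$ is agnostically learnable under $\gamma$, to excess error $\delta$, in time $n^{O(\Gamma^2/\delta^4)}$. Theorem 2.3 therefore gives time $n^{k^{1/3+o(1)}/\delta^4}$ for all spectrahedra of size $k$. Ball's bound gives $n^{O(k/\delta^4)}$.

## 5 Concluding remarks

The growth exponent of the Gaussian surface area of spectrahedra is $1/6$, and it is attained at the spectral edge of the Gaussian orthogonal ensemble. We have not determined the subpolynomial factor. It arises from logarithmic losses in each of $O(\log\log k)$ iterations, and it remains open whether $\Gamma_k\lesssim k^{1/6}$. The proof uses the symmetric matrix representation in (2), so it does not cover projections of spectrahedra.

## Supplementary material

### S1 Auxiliary results

The first lemma is the normal-ray argument of [17].

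**Lemma S1.** *Let $S$ be closed and convex with nonempty interior.*

*(i) For every Borel $f\ge0$,*
$$
\int f\,d\gamma\ge\int_{\partial S}\varphi(x)\int_0^\infty f(x+s\nu(x))\,e^{-s\,x\cdot\nu(x)-s^2/2}\,ds\,d\mathcal H(x).
$$

*(ii) For $H\ge1$ and $u>0$,*
$$
\gamma\{y\in S:\ y\cdot\nu>b_S(\nu)-u\text{ for some unit }\nu\text{ with }b_S(\nu)\le H\}\lesssim uH .
$$

*Proof.* For (i), apply the coarea formula to $d_S$. The metric projection from $\{d_S=s\}$ to $\partial S$ is $1$-Lipschitz, and the only preimage of a regular point $x$ is $x+s\nu(x)$.

For (ii), we may assume that such vectors $\nu$ exist. Let $\Phi(y)$ be the maximum of $y\cdot\nu-b_S(\nu)$ over them. The event implies $-u<\Phi\le0$. Wherever the convex function $\Phi$ is differentiable, its gradient is a maximizing unit vector. Hence, for almost every $s\le0$, almost every boundary point of $\{\Phi\le s\}$ satisfies $x\cdot\nu(x)\le H$. Part (i) with $f=1$ gives $\Gamma(\{\Phi\le s\})\lesssim H$. Integrate over $s\in(-u,0]$ by the coarea formula. ∎

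The next lemma rests on the action identity of [6, 10], whose proof we include.

**Lemma S2.** *Let $p$ be a probability density and let $h\ge0$ have positive integral. Suppose that both are bounded and compactly supported. Define the probability density $q=h\,P_\tau(p/P_\tau h)$, and put $W=W_2(p,q)$ and*
$$
\mathcal A=2\int q\log\frac{h^2}{q}\,d\gamma-2\int p\log\frac{(P_\tau h)^2}{p}\,d\gamma .
$$
*Then*
$$
\mathcal A\ge W^2\coth\tau-\tau W\sqrt{2\operatorname{Ent}(p)},\tag{3}
$$
$$
\operatorname{Ent}(q)-\operatorname{Ent}(p)\le\{\mathcal A\,(\mathcal A-W^2/\tau)\}^{1/2}.\tag{4}
$$

*Proof.* Put $U_s=P_{\tau-s}h$, $V_s=P_s(p/P_\tau h)$ and $\rho_s=U_sV_s$. Then $\rho_s$ is a probability density, $\rho_0=p$ and $\rho_\tau=q$.

The functions $U_s,V_s$ are uniformly bounded. For $0<s<\tau$ they are smooth and positive. By compactness of the supports, their logarithms and the derivatives of those logarithms grow polynomially in $x$, locally uniformly in $s$. This justifies the integrations by parts below. Bounded convergence justifies the limits at $s=0,\tau$, including continuity in $W_2$.

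The identity $\partial_s\rho=U\mathcal LV-V\mathcal LU$ is the continuity equation with velocity $\xi=\nabla\log U-\nabla\log V$. Set
$$
\mathcal K=\int_0^\tau\!\!\int|\xi|^2\rho\,d\gamma\,ds,\qquad
\mathcal I=\int_0^\tau\!\!\int|\nabla\log\rho|^2\rho\,d\gamma\,ds .
$$
Since $\mathcal L(U\log U)-(1+\log U)\mathcal LU=|\nabla U|^2/U$, and likewise for $V$,
$$
\frac d{ds}\int\rho\log\frac UV\,d\gamma=\int\rho\,(|\nabla\log U|^2+|\nabla\log V|^2)\,d\gamma .
$$
The parallelogram law and $U/V=U^2/\rho$ now give $\mathcal A=\mathcal K+\mathcal I$.

Next, $\frac d{ds}\operatorname{Ent}(\rho_s)=\int\rho\,\xi\cdot\nabla\log\rho\,d\gamma$. Hence $\operatorname{Ent}(q)-\operatorname{Ent}(p)\le(\mathcal K\mathcal I)^{1/2}$. By (T3), $\mathcal K\ge W^2/\tau$, which proves (4).

For (3), let $a=W_2(p,\gamma)$ and $\zeta(s)=W_2(p,\rho_s)-a$. By (T3), $\int_0^\tau\zeta'^2\le\mathcal K$. Since $|\zeta(s)|\le W_2(\rho_s,\gamma)$, (T1) gives $\int_0^\tau\zeta^2\le\mathcal I$. Among functions with endpoint values $-a$ and $W-a$, the integral $\int_0^\tau(\zeta'^2+\zeta^2)$ is minimized by the solution of $\zeta''=\zeta$. Evaluating that minimum gives
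$$
\mathcal A\ge W^2\coth\tau-2a(W-a)\tanh(\tau/2)\ge W^2\coth\tau-a\tau W .
$$
Finally, $a^2\le2\operatorname{Ent}(p)$ by (T1). ∎

### S2 Proof of Proposition 3.1

Put $\kappa=\sqrt{e^{2\tau}-1}$. The symmetry $g\mapsto-g$ shows that $\Psi_\beta$ is real. With an independent copy $g'$ of $g$,
$$
P_\tau\Psi_\beta(x)=\mathbb E\exp\{\beta A(x+\kappa(g'+\mathrm ig))\}=e^{\beta A(x)},
$$
by the mean value property of entire functions. For real symmetric $H,H'$, differentiating $|e^{s(H+\mathrm iH')}v|^2$ in $s$ gives $\|e^{H+\mathrm iH'}\|\le e^{\lambda_{\max}(H)}$. This proves the pointwise bound.

Gaussian integration by parts in $g$, together with $\kappa^2e^{-\tau}=2\sinh\tau$, gives
$$
\partial_\beta\Psi_\beta=e^\tau A(x)\Psi_\beta-2\sinh\tau\sum_iA_i\,\partial_i\Psi_\beta,\qquad\Psi_0=I .
$$
Let $\Pi$ be the metric projection onto $K$, and put $\omega=\varphi\exp\{-d_K^2/(2\tanh\tau)\}$. Then $\omega$ is continuously differentiable and
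$$
\nabla\log\omega=-x-\coth\tau\,(x-\Pi x).
$$
Because $A_i$ is symmetric, $2\operatorname{tr}(\Psi^\top A_i\partial_i\Psi)=\partial_i\operatorname{tr}(\Psi^\top A_i\Psi)$. Both $\Psi_\beta$ and its derivatives grow at most exponentially in $x$, so we may integrate by parts:
$$
\begin{aligned}
\frac d{d\beta}\int\|\Psi_\beta\|_{\mathrm F}^2\,\omega\,dx
&=2\int\operatorname{tr}\big\{\Psi_\beta^\top A(e^\tau x+\sinh\tau\,\nabla\log\omega)\Psi_\beta\big\}\,\omega\,dx\\
&=2\cosh\tau\int\operatorname{tr}\big\{\Psi_\beta^\top A(\Pi x)\Psi_\beta\big\}\,\omega\,dx .
\end{aligned}
$$
Now $A(\Pi x)\preceq zI$ and $\int\|\Psi_0\|_{\mathrm F}^2\,\omega\,dx\le k$. Gronwall's inequality proves (2). ∎

### S3 Proof of Proposition 3.2

Put
$$
\tau=\sqrt{\sigma\varepsilon},\qquad\eta=\tfrac12\tau^{3/2},\qquad R=\frac{L\tau}{7\varepsilon},
$$
so that $t=\sqrt\tau/L$. The hypotheses imply
$$
\tfrac12N^{-3}\le\eta\le\tau\le\varepsilon\le\sqrt\tau,\qquad L\tau\le C_0^{-1},\qquad R\ge L\sqrt\tau\ge1000\varepsilon.\tag{5}
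$$
Fix $A\in\mathcal P_N$, and write $\lambda=\lambda_A$ and $S=S_A$.

**Step 1: localization.** If $d_S(y)\le\varepsilon$, then $\lambda(y)\le1+N\varepsilon$. The layer in the definition of $m_N$ is therefore covered by at most $L$ sets
$$
\{d_S\le\varepsilon,\ 1+w\le\lambda\le1+2w\},\qquad w=2^i\sigma\varepsilon\ge\tau^2 .
$$
Fix one of them. For real $J\ge0$, let $S_J=(1+Jw)S$ and $d_J=d_{S_J}$. Let $E$ be the part of the fixed set on which $|y|\le N^2$ and $\mathbb B(y,2\eta)\subset S_3$.

The discarded part has measure $O(\varepsilon)$. Indeed, $\mathbb P(|g|>N^2)\le N^{-3}$. If $y\in S_2$ and $\mathbb B(y,2\eta)\not\subset S_3$, some unit $\nu$ satisfies
$$
(1+2w)b_S(\nu)\ge y\cdot\nu>b_{S_3}(\nu)-2\eta .
$$
Then $wb_S(\nu)<2\eta$, so $b_{S_3}(\nu)\le2\eta(3+1/w)\le4\tau^{-1/2}$. By Lemma S1(ii), such points have measure $O(\eta\tau^{-1/2})=O(\varepsilon)$.

It is thus enough to assume $\gamma(E)\ge\varepsilon$ and prove
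$$
\gamma(E)\lesssim\frac{L\varepsilon}{t}\,m_N\big(t,\sigma/(C_0L)\big).\tag{6}
$$

**Step 2: decomposition into shells.** Take $\beta=L/w\le N^5$ and $h=e^{-\beta}\|\Psi_\beta\|_{\mathrm F}$. By Proposition 3.1 and Jensen's inequality,
$$
P_\tau h(y)\ge e^{\beta(\lambda(y)-1)}\ge e^L\qquad(y\in E).
$$
Also $h(x)\le\sqrt N\exp(3N^6|x|)$. Since $|y|\le N^2$ and $n\le N$, Gaussian concentration shows that the region $|x|>N^8$ contributes at most $1$ to $P_\tau h(y)$ when $N\ge N_0$.

For integers $j\ge0$, let
$$
h_j=h\,\mathbf 1\{j\eta\le d_3<(j+1)\eta,\ |x|\le N^8\}.
$$
At most $3N^{11}$ of these functions are nonzero. We can therefore partition $E$ into at most $3N^{11}$ Borel sets $E_j$ such that $P_\tau h_j\ge e^LN^{-12}$ on $E_j$. Discard those with $\gamma(E_j)<N^{-14}$. The union $E'$ of the others satisfies $\gamma(E')\ge\gamma(E)/2$.

**Step 3: transport of one piece.** Fix a retained $j$. Apply Lemma S2 to $p_j=\mathbf 1_{E_j}/\gamma(E_j)$ and $h_j$, obtaining $q_j$, $W$ and $\mathcal A$. Note that $\operatorname{Ent}(p_j)\le14\log N$. Let $(Y,X)$ be an optimal coupling of $p_j$ and $q_j$, and put $D=|X-Y|$. Almost surely, $j\eta\le d_3(X)<(j+1)\eta$.

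For $J\ge0$ we have $(1+Jw)\cosh\tau-1\le(0.55+1.55J)w$. Jensen's inequality and (2), with $z=1+Jw$, give
$$
\begin{aligned}
2\int q_j\log\frac{h_j^2}{q_j}\,d\gamma
&\le\coth\tau\;\mathbb Ed_J(X)^2+2\log\int h^2e^{-d_J^2/(2\tanh\tau)}\,d\gamma\\
&\le\coth\tau\;\mathbb Ed_J(X)^2+2\log N+(2.2+6.2J)L .
\end{aligned}
$$
The other term of $\mathcal A$ is at most $-4L+48\log N+28\log N$. Since $L=100\log N$, combining these bounds with (3) yields
$$
W^2\coth\tau-\sqrt L\,\tau W\ \le\ \mathcal A\ \le\ \coth\tau\;\mathbb Ed_J(X)^2+(7J-1)L\qquad(J\ge0).\tag{7}
$$

*Upper bound on $W$.* We claim that either $W\le2\eta$ or $W\ge\|d_3(X)\|_2+\eta$. For $j=0$ this follows from $\|d_3(X)\|_2\le\eta$. For $j\ge1$, the inclusion $\mathbb B(Y,2\eta)\subset S_3$ gives $D\ge d_3(X)+2\eta\ge(j+2)\eta$, which proves the claim.

In the second alternative, (7) with $J=3$ gives $\eta W\le20L\tau+\sqrt L\tau^2W$. By (5), $\sqrt L\tau^2\le\eta/2$. In both alternatives, therefore,
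$$
W\le80L\tau^{-1/2}.\tag{8}
$$
Consequently $\sqrt L\,\tau W\le L/2$, and (7) implies
$$
\mathbb E\{D^2-d_J(X)^2\}\le(7J-\tfrac12)L\tanh\tau\qquad(J\ge0).\tag{9}
$$

*Lower bound on $W$.* Since $d_0(X)\le D+\varepsilon$, the case $J=0$ of (9) gives $2W\varepsilon+\varepsilon^2\ge L\tau/3$. As $\varepsilon^2\le\tau$ and $L\ge100$,
$$
W\ge R.\tag{10}
$$

*Distance gained.* For $J\ge3$ we have $Y\in S_J$, so $d_J(X)\le D$. By (9) and (10),
$$
W-\|d_3(X)\|_2\le21L\tau/W\le147\varepsilon .
$$
The shell has width $\eta\le\varepsilon$, so $D\ge d_3(X)\ge W-148\varepsilon\ge W/2$ almost surely. A second use of (9) gives $\mathbb E\{D-d_J(X)\}\le14JL\tau/W\le98J\varepsilon$. Hence
$$
\mathbb Ed_J(X)\ge W-150J\varepsilon\qquad(J\ge3).\tag{11}
$$

*Entropy gained.* By (7), $\mathcal A\le W^2\coth\tau+20L$. Using $\coth\tau\le\tau^{-1}+\tau$ and (8), we obtain $\mathcal A-W^2/\tau\lesssim L^2$. By (5) and (10), $W^2/\tau\ge L^2$, so $\mathcal A\lesssim W^2/\tau$. Now (4) gives
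$$
\operatorname{Ent}(q_j)\le\operatorname{Ent}(p_j)+CW/t.\tag{12}
$$

**Step 4: recombination.** Let $\bar q_j$ be the law of $Y+(R/W)(X-Y)$. By (10) this is a point of the geodesic from $p_j$ to $q_j$, and $W_2(p_j,\bar q_j)\le R$. By (11) and the Lipschitz property of $d_J$, the mean of $d_J$ under $\bar q_j$ is at least $R-150J\varepsilon$. By (T2), (12) and (5),
$$
\operatorname{Ent}(\bar q_j)\le L+CR/t\lesssim R/t .
$$

Average over $j$ with weights $\gamma(E_j)/\gamma(E')$. Entropy is convex, and $W_2^2$ is jointly convex. With $p=\mathbf 1_{E'}/\gamma(E')$, we obtain a density $\bar q$ such that
$$
\bar W:=W_2(p,\bar q)\le R,\qquad
\operatorname{Ent}(\bar q)\lesssim\frac Rt,\qquad
\int d_J\,\bar q\,d\gamma\ge R-150J\varepsilon\quad(J\ge3).\tag{13}
$$

From now on, let $(Y,X)$ be an optimal coupling of $p$ and $\bar q$, and let $D=|X-Y|$. Then $\bar W\ge\mathbb ED\ge R-450\varepsilon\ge R/2\ge t$. For $0\le s\le t$, put
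$$
Z_s=Y+(s/\bar W)(X-Y).
$$
By (T2) and (13), the law of $Z_s$ has entropy at most $\log\{1/\gamma(E')\}+C$.

For $J\ge3$,
$$
0\le|Z_s-Y|-d_J(Z_s)\le D-d_J(X),
$$
and the right side has mean at most $150J\varepsilon$. Moreover, $\mathbb E(D-\bar W)^2=2\bar W(\bar W-\mathbb ED)\le900\bar W\varepsilon$. Therefore
$$
\mathbb E\big||Z_s-Y|-s\big|\le30t\sqrt{2\varepsilon/R}=30\sqrt{14}\,L^{-3/2}\varepsilon\le\varepsilon .
$$
It follows that
$$
\mathbb E|d_J(Z_s)-s|\le151J\varepsilon\qquad(J\ge3).\tag{14}
$$

**Step 5: disjoint layers.** Put $J_*=t/(2000L\varepsilon)\ge6$. For $s\in[t/4,t/2]$, define
$$
\Omega_s=\{x:\ |d_3(x)-s|\le1000L\varepsilon,\ x\notin S_{J_*}\}.
$$
Markov's inequality and (14), applied with $J=3$ and $J=J_*$, give $\mathbb P(Z_s\in\Omega_s)\ge1-1/L$.

Any random vector $Z$ with density $\rho$ satisfies the entropy inequality $\mathbb P(Z\in\Omega)\log\{1/\gamma(\Omega)\}\le\operatorname{Ent}(\rho)+\log2$. Thus
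$$
(1-1/L)\log\{1/\gamma(\Omega_s)\}\le\log\{1/\gamma(E')\}+C .
$$
Since $\log\{1/\gamma(E')\}\le L$, we conclude that $\gamma(\Omega_s)\gtrsim\gamma(E)$.

The map $A'=A/(1+3w)$ belongs to $\mathcal P_N$, and $S_{A'}=S_3$. On $\Omega_s$ we have $d_3\le t$ and
$$
\lambda_{A'}-1\ge\frac{(J_*-3)w}{1+3w}\ge\frac{J_*\sigma\varepsilon}{8}\ge\frac{\sigma t}{C_0L}.
$$
The union of the sets $\Omega_s$ therefore has measure at most $m_N(t,\sigma/(C_0L))$. Values of $s$ spaced $3000L\varepsilon$ apart give at least $ct/(L\varepsilon)$ disjoint sets. This proves (6). ∎

### S4 Proofs for Section 2

We first record a normalization. Suppose that the set (1) contains $\mathbb B(0,u)$. Then $\pm A(x)\preceq A_0$ for $|x|\le u$. Hence $A_0\succeq0$, and every $A(x)$ vanishes on $\ker A_0$. Restricting to the range of $A_0$ and conjugating by $A_0^{-1/2}$ gives a representation of size at most $k$ with
$$
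S=\{\lambda_A\le1\},\qquad\|A(x)\|\le|x|/u.\tag{15}
$$

**Proof of Theorem 2.1.**

*Reduction to $\mathcal P_N$.* Factoring out the kernel of $x\mapsto A(x)$ changes neither $\Gamma(S)$ nor $r(S)$, so we may assume $n\le k^2$. If $x_0$ is the point of $S$ nearest the origin, then $|x-x_0|\le|x|$ on $S$, and so $\Gamma(S)\le\Gamma(S-x_0)$. We may thus assume $0\in S$.

By monotonicity of surface area for convex bodies, the area of $\partial S\cap\mathbb B(0,u)$ is at most that of the sphere of radius $u$. Write $\varphi$ as the integral of its radial derivative and apply Fubini's theorem. This gives
$$
\int_{\partial S\setminus\mathbb B(0,n)}\varphi\,d\mathcal H\le\mathbb E\big[|g|\mathbf 1\{|g|>n\}\big]\le1 .
$$

Let $K=S\cap\mathbb B(0,n)$. Suppose first that $K$ contains no ball of radius $n^{-2}$. By John's ellipsoid theorem, $K$ lies in a slab of width $2/n$, which we take orthogonal to $e_1$. The integral $\int_{\partial K}|\nu_i|\varphi\,d\mathcal H$ is at most the Gaussian measure of the projection of $K$ onto $e_i^\perp$. This is at most $1$ for $i=1$ and at most $2/n$ otherwise. Since $\sum_i|\nu_i|\ge1$, we get $\Gamma(S)\le4$, and we are done.

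Otherwise $\mathbb B(x_1,n^{-2})\subset S$ for some $|x_1|\le n$. With $x_2=n^{-2}x_1$, convexity gives $\mathbb B(x_2,n^{-4})\subset S$. Also $\varphi(x)\le e^{3/2}\varphi(x-x_2)$ on $\mathbb B(0,n)$, so $\Gamma(S)\lesssim1+\Gamma(S-x_2)$. By (15), it remains to treat $S=S_A$ with $A\in\mathcal P_N$ and $N=k^8+N_0$.

*Reduction to a layer.* Put $\mu=2r(S)^{1/2}\le N$. Apply Lemma S1(i) to $f=M\mathbf 1\{M>\mu\}$. Since $M(x+s\nu(x))\ge x\cdot\nu(x)$, the part of $\partial S$ with $x\cdot\nu(x)>\mu$ has Gaussian area at most
$$
C\,\mathbb E\big[M(g)\mathbf 1\{M(g)>\mu\}\big]\le2C\,\mathbb E|M(g)-\mathbb EM(g)|\le2C .
$$
The last step is the Gaussian Poincaré inequality for the $1$-Lipschitz function $M$.

For the rest of the boundary, put $\varepsilon_0=1/\mu$ and $\sigma_0=1/(2\mu)$. If $x\cdot\nu(x)\le\mu$ and $\varepsilon_0/2\le s\le\varepsilon_0$, then
$$
\lambda_A(x+s\nu(x))\ge1+\frac{s}{x\cdot\nu(x)}\ge1+\sigma_0\varepsilon_0 .
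$$
On this range the exponential factor in Lemma S1(i) is at least $e^{-3/2}$. Hence
$$
\Gamma(S)\lesssim1+m_N(\varepsilon_0,\sigma_0)/\varepsilon_0.\tag{16}
$$

*Iteration.* Define
$$
\varepsilon_{i+1}=\frac{(\sigma_i\varepsilon_i)^{1/4}}L,\qquad
\sigma_{i+1}=\frac{\sigma_i}{C_0L},\qquad
u_i=\log\frac{\sigma_i}{\varepsilon_i^3}.
$$
The condition $\varepsilon_{i+1}\ge C_0L\varepsilon_i$ is equivalent to $u_i\ge4\log(C_0L^2)$. While it holds,
$$
u_{i+1}=u_i/4+\log(L^2/C_0)\le u_i/2 .
$$
Since $u_0\le L$, the condition first fails at an index $I\le\log_2L$. For $N_0$ large enough, $N^{-2}\le\sigma_i\le\varepsilon_i\le1$ for all $i\le I$. Proposition 3.2 therefore applies at every $i<I$. At the final index,
$$
\varepsilon_I^{-1}=e^{u_I/3}\sigma_I^{-1/3}\le(C_0L^2)^{4/3}\{2\mu(C_0L)^I\}^{1/3}.
$$
Using $m_N\le1$ and (16), we obtain
$$
\Gamma(S)\lesssim(CL^2)^I\varepsilon_I^{-1}\le\mu^{1/3}\exp(C\log^2L).
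$$
Since $L\lesssim\log k$, the theorem follows. ∎

**Proof of Proposition 2.2.** Translate $S$ so that (15) holds, and put $a(v)=(v^\top A_iv)_{i\le n}$. If $x\in\partial S$ and $v$ is a unit top eigenvector of $A(x)$, then $\{y:y\cdot a(v)\le1\}$ supports $S$ at $x$. At a regular point, therefore, $\nu(x)=a(v)/|a(v)|$.

Any $m\ge k$ quadratic polynomials in $k$ variables realize at most $(Cm/k)^k$ sign patterns [23, 18]. Hence the half-spaces $\{y:y\cdot a(v)>0\}$, $v\in\mathbb R^k$, form a class of VC dimension $O(k)$. Its $\delta$-packing numbers in $L^1(\gamma)$ are at most $(C/\delta)^{Ck}$ [21, Section 8.3].

The $L^1(\gamma)$ distance between two such half-spaces equals the angle between their normals divided by $\pi$. The normals of $S$ thus have Euclidean covering numbers at most $(C/\delta)^{Ck}$. Dudley's entropy integral [21, Section 8.1] gives $\mathbb EM(g)\lesssim\sqrt k$. ∎

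**Proof of Theorem 2.3.** The upper bound follows from Theorem 2.1 and Proposition 2.2.

For the lower bound, let $(A_i)$ be a Frobenius-orthonormal basis of the symmetric matrices. Then $A(g)$ is a Gaussian orthogonal ensemble matrix, and $|\nabla\lambda_A|=1$ almost everywhere. By [20], $k^{1/6}\{\lambda_A(g)-\sqrt{2k}\}$ converges in distribution. So there is an interval $T$ of length $O(k^{-1/6})$ such that, by the coarea formula,
$$
\tfrac12\le\mathbb P\{\lambda_A(g)\in T\}=\int_T\Gamma(\{\lambda_A\le z\})\,dz\le|T|\,\Gamma_k .\qquad∎
$$

**Proof of Corollary 2.4.** Write $G=A_0+A(g)$ and $F(x)=\lambda_{\max}(A_0+A(x))$. Wherever $F$ is differentiable, $\nabla F=(v^\top A_iv)_i$ for a unit top eigenvector $v$. Hence $|\nabla F|\ge\underline\sigma$ almost everywhere. The sublevel sets of $F$ are spectrahedra of size $k$, so the coarea formula gives
$$
\underline\sigma\,\mathbb P\{z<F(g)\le z+u\}\le\int_z^{z+u}\Gamma(\{F\le s\})\,ds\le u\,\Gamma_k .
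$$
A random variable with density at most $b$ has variance at least $1/(12b^2)$, which gives the last assertion. ∎

### S5 Proof of Corollary 4.1

Fix $u>0$, put $\beta=(\log k)/u$, and let $F_\beta(H)=\beta^{-1}\log\operatorname{tr}e^{\beta H}$. Then $0\le F_\beta-\lambda_{\max}\le u$. Duhamel's formula and Hölder's inequality for Schatten norms give
$$
\Big|\frac{d^j}{ds^j}\operatorname{tr}e^{\beta(H+sH')}\Big|\le(\beta\|H'\|)^j\operatorname{tr}e^{\beta(H+sH')}.
$$
Thus the $j$th derivative of $F_\beta$ in direction $H'$ is $O(\beta^{j-1}\|H'\|^j)$ for $j\le3$.

Compose $F_\beta$ with a smooth step function of width $u$. The composite has third directional derivative $O(u^{-3}\|H'\|^3\log^2k)$. Replace $Y_i$ by $G_i$ one matrix at a time. The Taylor terms of order at most two have equal expectations, so the total replacement error is $O(M_3u^{-3}\log^2k)$. By Corollary 2.4, removing the smoothing costs $O(u\Gamma_k/\underline\sigma)$. Optimizing over $u$ completes the proof. ∎
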